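\documentclass{amsart}
\usepackage{amsmath,amssymb,mathrsfs}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem*{theorem*}{Theorem}
\newtheorem*{corollary*}{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{para}[theorem]{}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\fu}{\mathfrak{u}}
\newcommand{\fY}{\mathfrak{Y}}
\newcommand{\fC}{\mathfrak{C}}
\newcommand{\sD}{\mathscr{D}}
\newcommand{\sP}{\mathscr{P}}
\DeclareMathOperator{\Exp}{Exp}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\mult}{mult}
\DeclareMathOperator{\Conv}{Conv}

\title[Purity of $p$-adic exponents]{Purity of $p$-adic exponents, and overholonomicity under a non-Liouvilleness condition in codimension one.}
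\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that the $p$-adic exponents of an overconvergent isocrystal along an arbitrary curve are controlled by its exponents at general points of the boundary divisors of one normal compactification. The isocrystal need not be tame or have a Frobenius structure, and the boundary may have any singularities. As a corollary, a non-Liouvilleness condition in codimension one implies overholonomicity and the finiteness of rigid cohomology.
\end{abstract}

\maketitle
\setcounter{section}{-1}

\section{Introduction.}

M.\ Kashiwara \cite{Kas} shows that the quasi-unipotence of a complex local system is decided in codimension one, however singular the boundary may be:

\begin{theorem*}[\cite{Kas}]
Let $T$ be a hypersurface in a complex manifold $X$. If a local system on $X\setminus T$ has quasi-unipotent monodromy around the general points of $T$, then it has quasi-unipotent monodromy along every holomorphic disc in $X$ that meets $T$ only at its center.
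\end{theorem*}

For an overconvergent isocrystal in characteristic $p$, the eigenvalues of monodromy are replaced by the $p$-adic exponents of Christol and Mebkhout \cite{CM}. Here even finiteness depends on them, since a Liouville exponent can make cohomology infinite-dimensional. A Frobenius structure forces the exponents to be rational. In its presence, rigid cohomology is finite-dimensional \cite{KedFin} and the isocrystal is overholonomic \cite{CT}, as predicted by Berthelot's conjecture \cite[5.3.6 D]{Ber}. Without a Frobenius structure, the conjecture needs some non-Liouvilleness condition \cite[Introduction]{CarHol}, and the problem is to find one that can be read from the given differential equation.

Miyatani \cite{Miy} treats the hypergeometric equations on $\mathbb{G}_{\mathrm m}$. By writing them as multiplicative convolutions, he proves their overholonomicity when the parameters are non-resonant and generate a group without Liouville numbers. In higher dimension, the results of Shiho \cite{ShiLog} and of Caro and Tsuzuki \cite{CT} apply to isocrystals which are tame along a normal crossing divisor and have exponents in such a group. Caro \cite{Car} observes that it suffices to have these properties on a generically \'etale alteration. Kedlaya \cite{KedFam} proves that every overconvergent isocrystal becomes tame on some alteration. This alteration is not explicit, however. Its boundary contains exceptional divisors, lying over the singular points of the original boundary and over the points where the wild ramification degenerates, and these results give no information on the exponents along them.

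\vspace{5mm}
In this article we show that the exceptional divisors never have to be examined. Let $\Sigma$ be a subgroup of $\Z_p$ that contains $\Z$, contains no Liouville number, and has $\Z_p/\Sigma$ torsion-free. The rational numbers in $\Z_p$ form such a group, and so do the algebraic ones. We say that an isocrystal \emph{has exponents in $\Sigma$} along a germ of a curve if, on a finite cover of the germ, it is a successive extension of Kummer modules with exponents in $\Sigma$. We say the same along a prime divisor if this holds for one germ through a general point of the divisor.

\begin{theorem*}[Theorem \ref{thm:purity}]
Let $X$ be a normal variety over a perfect field of characteristic $p$, let $U\subset X$ be a smooth dense open subset, and let $E$ be an overconvergent isocrystal on $U$. Assume that $E$ has exponents in $\Sigma$ along every prime divisor of $X$ contained in $X\setminus U$.

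Then $E$ has exponents in $\Sigma$ along every germ of a curve centered on $X$.
\end{theorem*}

We deduce this from a maximum principle, Theorem \ref{thm:max}, which holds for every overconvergent isocrystal, with Liouville exponents or not. The theorem gives the following form of Berthelot's conjecture for isocrystals without Frobenius structure.

\begin{corollary*}[Theorem \ref{thm:overhol}]
In the situation above, assume that $X$ is proper. Then $H^*_{\mathrm{rig}}(U,E)$ is finite-dimensional. If $X$ is the special fiber of a smooth proper formal scheme $\sP$ and $X\setminus U$ is any divisor, then $E$ defines a quasi-$\Sigma$-unipotent, hence overholonomic, $\sD^\dag_{\sP,\Q}$-module.
\end{corollary*}

The hypothesis is empty when the boundary has codimension at least two. Thus \emph{every} overconvergent isocrystal on the smooth locus of a normal proper variety is quasi-unipotent along all curves and has finite-dimensional cohomology (Corollary \ref{cor:small}). The hypothesis also holds for every overconvergent regular singular system with algebraic exponents in $\Z_p$, in any number of variables, provided that its polar divisor stays reduced modulo $p$ (Corollary \ref{cor:alg}).

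Our plan is the natural one over $\mathbb{C}$: split the monodromy around an exceptional curve according to its eigenvalues, apply the residue theorem to each piece, and use the negativity of the intersection form. The first step is not available $p$-adically, because the $p$-adic Fuchs theorem presupposes the non-Liouvilleness that we want to prove. We replace the splitting by a sequence of idempotents which become horizontal faster than their norms grow. The $m$-th idempotent gives a residue formula modulo $p^m$, and this suffices. The construction rests on Dwork's definition of exponents \cite{Dwo}; exponents on polyannuli and in families are studied in \cite{Gac,KedFam,Wan}. The device of moderate and negligible sequences is borrowed from Robinson's asymptotic numbers \cite{Rob}.

\vspace{5mm}
The article has four sections.

Section 1 reviews $p$-adic exponents in a form that needs no non-Liouvilleness condition.

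Section 2 constructs the idempotents and proves the residue formula, which is the main analytic step.

Section 3 defines the exponents of an isocrystal along curves and divisors, and turns the residue formula into an inequality of intersection numbers.

Section 4 contains the main theorem and its applications.

\subsection*{Conventions and Notations.}

We fix a complete discrete valuation ring $V$ of mixed characteristic $(0,p)$, with fraction field $K$ and perfect residue field $k$. We normalize $|p|=p^{-1}$, and write $\Omega$ for a completed algebraic closure of $K$. Varieties are integral and separated. Analytic spaces are taken in the sense of Berkovich, and $A_I$ is the annulus $|t|\in I$. An overconvergent isocrystal on $U$ is understood to be overconvergent along the whole boundary of a compactification, and to have positive rank. ``Normal crossing'' means strict normal crossing.

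The group $\Sigma$ is always as above. The condition on $\Z_p/\Sigma$ costs nothing: no nonzero integral multiple of a Liouville number is non-Liouville, so a group without Liouville numbers may be replaced by its saturation.

\section{$p$-adic exponents.}

\subsection{$p$-adic Liouville numbers.}

\begin{para}
For $a\in\Z_p$, let $\langle a\rangle_m$ be the least archimedean absolute value of an integer congruent to $a$ modulo $p^m$. Then $a$ is a Liouville number if and only if $a\notin\Z$ and $\liminf_m\langle a\rangle_m/m<\infty$.

Let $\fu$ be a non-principal ultrafilter on the positive integers. ``For most $m$'' means ``for all $m$ in some member of $\fu$''. Sequences need only be defined for most $m$, and limits and the symbol $O(m)$ are taken along $\fu$. We put
\[
N=N_\fu=\{a\in\Z_p\mid \langle a\rangle_m=O(m)\},\qquad G=\Z_p/N,\qquad G_\Q=G\otimes\Q .
\]
Note that $N$ is a subgroup containing $\Z$. Let $\Sigma_\fu$ be the subspace of $G_\Q$ spanned by the image of $\Sigma$.
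\end{para}

\begin{lemma}\label{lem:ultra}
If $a\in\Z_p$ maps into $\Sigma_\fu$ for every $\fu$, then $a\in\Sigma$.
\end{lemma}

\begin{proof}
Every $\fu$ contains a set $\{m\mid\langle na-s\rangle_m\le Cm\}$ with $n\geq1$, $s\in\Sigma$ and $C>0$. Finitely many such sets cover all large $m$, since otherwise their complements would lie in a common non-principal ultrafilter. After taking a common multiple of the $n$'s, we find $n$, $C$ and elements $s_m$ of a finite set $S\subset\Sigma$ such that $\langle na-s_m\rangle_m\le Cm$ for all large $m$. We may assume that the elements of $S$ are distinct modulo $\Z$.

We have $\langle s_m-s_{m+1}\rangle_m\le 3Cm$. As $\Sigma$ has no Liouville number, $s_m$ is eventually equal to a fixed $s$. Choose integers $n_m\equiv na-s \pmod{p^m}$ of size at most $Cm$. Since $n_{m+1}\equiv n_m\pmod{p^m}$, they are eventually constant. Hence $na-s\in\Z$, and $a\in\Sigma$.
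\end{proof}

From now on $\fu$ is fixed, unless we say otherwise.

\subsection{The Robba condition.}

\begin{para}\label{para:robba}
We use the following bound of Dwork and Robba (\cite{DR}, \cite[\S18.2]{KedBook}). Suppose that a differential system of rank $r$ has a matrix of norm at most $b$ on an open disc of radius $R$, and that its fundamental solution $1+\sum_{j\geq1} Y_jz^j$ converges on this disc. Then
\begin{equation}\label{eq:DR}
|Y_j|R^j\le C j^{r-1},
\end{equation}
where $C$ depends only on $p$, $r$ and an upper bound for $bR$.

Let $M$ be a vector bundle with an action of $\theta=t\,\partial/\partial t$ on a reduced affinoid space. The space will be the product of an affinoid with a closed annulus, or one of the spaces $S_\epsilon$ in \ref{para:chart}. We say that $M$ is \emph{Robba} for $\theta$ if the operator norms of the $\binom{\theta}{j}$ grow at most polynomially in $j$.

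This is equivalent to the usual condition that the generic radius of convergence in the direction $t$ be $|t|$ at each point of the Shilov boundary. Indeed, the norm of a section is equivalent to the maximum of its norms at these points, where (\ref{eq:DR}) applies to the generic disc. The Leibniz rule then bounds the operator norms, because $\binom\theta j$ has norm at most $1$ on functions. The condition is stable under tensor products and duals. Over an open annulus, we require it over every closed subannulus.
\end{para}

\begin{para}
Let $M$ be Robba. For a locally analytic function $g(z)=\sum_j g_j\binom zj$ on $\Z_p$, we put $g(\theta)=\sum_j g_j\binom\theta j$. This defines a ring homomorphism, by the density of polynomials. Suppose that on each coset $a+p^m\Z_p$ the function $g$ is a restricted power series in $(z-a)/p^m$ of Gauss norm at most $b$. Amice's theorem \cite{Ami} gives $|g_j|\le b\,|\lfloor j/p^m\rfloor!|$. Therefore
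\begin{equation}\label{eq:amice}
\|g(\theta)\|\le b\,C^{m+1}
\end{equation}
for a constant $C$ independent of $g$ and $m$.

The characteristic function of $a+p^m\Z_p$ gives a projector $P_{a,m}$. If $v=P_{a,m}v$, if $g$ factors through $\Z/p^m\Z$, and if the $f_n$ are independent of $t$, then
\begin{equation}\label{eq:shift}
g(\theta)\Big(\sum_n f_nt^n\cdot v\Big)=\sum_n g(n+a)f_nt^n\cdot v .
\end{equation}
After extending scalars, the image of $P_{a,m}$ is the space on which $\zeta^\theta$ acts as $\zeta^a$ for all $\zeta\in\mu_{p^m}$. The operators $\zeta^\theta$ are the parallel transports along $t\mapsto\zeta t$, so they respect tensor products and horizontal maps.
\end{para}

\subsection{Bases of eigenvectors.}

\begin{para}
Let $L$ be a complete extension of $K$. A \emph{box} is a product $B=A_{I_1}\times\dots\times A_{I_d}$ of open annuli over $L$, with coordinates $t_i$ and derivations $\theta_i=t_i\,\partial/\partial t_i$. Let $M$ be a free module of rank $r$ on $B$, with an integrable connection which is Robba for all $\theta_i$.

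A sequence $v=(v_m)$ in $M$ is \emph{moderate} if $\lim\|v_m\|^{1/m}<\infty$ on every closed box in $B$. It is \emph{negligible} if all these limits are zero. We write $M^\sharp$ for the moderate sequences modulo the negligible ones, and we use the same words for sequences in a Banach space. Then $L^\sharp$ is a field and $M^\sharp$ is free of rank $r$ over $\cO^\sharp$. The $\theta_i$ act on $M^\sharp$, as does any sequence of operators with moderate norms.

For $a\in\Z_p^d$, let $P_{a,m}$ be the product of the projectors attached to the $d$ variables. We say that $v$ \emph{has weight} $a$ if $P_{a,m}v_m=v_m$ for most $m$. Weights add under products.
\end{para}

\begin{lemma}\label{lem:functions}
Let $f$ be a moderate sequence of functions on $B$.

\textup{(i)} If $l_m/m\to\infty$, then any sum of terms $c\,t^n$ of $f_m$ with $\max_i|n_i|\geq l_m$ gives a negligible sequence.

\textup{(ii)} If $f$ is not negligible, then $\log|f_m|_\rho=O(m)$ for every Gauss norm $|\cdot|_\rho$ on $B$. If moreover $d=1$, the left and right slopes of $\log|f_m|_\rho$, as a function of $\log\rho$, are $O(m)$.

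\textup{(iii)} Suppose that $f$ has weight $a$ and is not negligible. Then $a\in N^d$, and $f$ is a unit of $\cO^\sharp$. If $a=0$, then $f\in L^\sharp$.
\end{lemma}

\begin{proof}
(i) If a closed box $B'$ lies in the interior of a closed box $B''$, there is $\delta<1$ with $\|t^n\|_{B'}\le\delta^{\max|n_i|}\|t^n\|_{B''}$ for all $n$.

(ii) The function $\lim\frac1m\log|f_m|_\rho$ is convex in $\log\rho$, on an open set, with values in $[-\infty,\infty)$. It is therefore finite everywhere or identically $-\infty$. In the second case $f$ is negligible, since the norm on a closed box is attained at a vertex. The bound for the slopes follows from the convexity of $\log|f_m|_\rho$.

(iii) The monomials of $f_m$ have exponents congruent to $a$ modulo $p^m$. By (i) we may discard all of them except one with a smallest exponent $n_m$. We may discard that one too unless $n_m=O(m)$, that is, unless $a\in N^d$. In the remaining case $(t^{n_m})$ is a unit of $\cO^\sharp$, and $f$ is its product with a nonzero element of $L^\sharp$.
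\end{proof}

\begin{proposition}\label{prop:basis}
\textup{(i)} The module $M^\sharp$ has a basis $v_1,\dots,v_r$ whose members have weights $a_1,\dots,a_r\in\Z_p^d$. It can be chosen independently of $\fu$.

\textup{(ii)} If $v$ has weight $a$, then its $k$-th coordinate in such a basis has weight $a-a_k$. In particular, this coordinate vanishes unless $a-a_k\in N^d$.

\textup{(iii)} The multiset of the images of the $a_k$ in $G^d$ does not depend on the basis.
\end{proposition}

\begin{proof}
(i) We use Dwork's construction. Fix a basis $e_1,\dots,e_r$ of $M$ and a Gauss norm $|\cdot|_\rho$. The projector $P_{a,m}$ is the sum of the $P_{b,m+1}$ with $b\equiv a\pmod{p^m}$. By multilinearity, we can thus choose the $a_k$ modulo $p^m$ successively so that
\[
w_m=P_{a_1,m}e_1\wedge\dots\wedge P_{a_r,m}e_r\quad\text{satisfies}\quad|w_m|_\rho\geq1\quad\text{for all }m .
\]
The sequences $v_k=(P_{a_k,m}e_k)$ are moderate by (\ref{eq:amice}). The same construction for $\det M^\vee$ gives a sequence $w'$. The function $\langle w,w'\rangle$ has a weight and is not negligible, so it is a unit by Lemma \ref{lem:functions} (iii). Hence the $v_k$ form a basis.

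For (ii), apply $P_{a,m}$ to the expansion of $v$ and use (\ref{eq:shift}). It follows that the transition matrix between two such bases is block diagonal with respect to the classes in $G^d$, which gives (iii).
\end{proof}

\begin{definition}
We call a basis as above an \emph{eigenbasis}, and denote the multiset in (iii) by $\Exp(M)$.
\end{definition}

\begin{remark}\label{rem:CM}
An eigenbasis remains one after extending $L$ or shrinking $B$. Under pull-back by a monomial map, its weights transform like the exponents of monomials. On an annulus, $\Exp(M)$ is therefore defined without assuming that $M$ is free, by restricting to any relatively compact subannulus.

For $d=1$, the tuple $(a_k)$ constructed in (i) is the exponent of $M$ in the sense of \cite{CM,Dwo}, up to a convention of sign. Weakly equivalent tuples have the same image in $G$. The $p$-adic Fuchs theorem (\cite{CM}; see \cite[\S1.5]{ShiCut}) says that a module on an open annulus is \emph{$\Sigma$-unipotent}, that is, a successive extension of modules $(\cO,d+a\,dt/t)$ with $a\in\Sigma$, if and only if it is Robba and has an exponent in $\Sigma^r$. By Lemma \ref{lem:ultra}, the last condition is equivalent to asking that $\Exp(M)$ map into $\Sigma_\fu$ for every $\fu$.
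\end{remark}

\begin{lemma}\label{lem:eigenvalue}
Let $v\in M^\sharp$ be nonzero and have a weight whose $i$-th component is $b$. If $\theta_iv=\beta v$ with $\beta\in L^\sharp$, then $|\beta_m-b|\le p^{-m}$ for most $m$.
\end{lemma}

\begin{proof}
Suppose not. Let $g_m(z)$ be $(z-\beta_m)^{-1}$ on $b+p^m\Z_p$ and zero elsewhere. For most $m$, this is a restricted power series in $(z-b)/p^m$ of Gauss norm at most $p^m$. By (\ref{eq:amice}), the sequence $v_m=g_m(\theta_i)(\theta_i-\beta_m)v_m$ is negligible, a contradiction.
\end{proof}

\section{A residue formula for each exponent.}

\subsection{Idempotents in families.}

Let $W$ be a connected reduced affinoid space over $\Omega$, and let $I$ be an open interval. Let $M$ be a vector bundle on $W\times A_I$ with a connection relative to $W$ which is Robba. Each point $y\in W$ gives a Robba module $M_y$ on the annulus over $\mathcal H(y)$. We fix $t_0\in\Omega$ with $|t_0|\in I$, and write $M_0$ for the restriction of $M$ to $W\times\{t_0\}$.

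\begin{proposition}\label{prop:family}
\textup{(i)} The multiset $\Exp(M_y)$ is independent of $y$.

\textup{(ii)} Let $\alpha\in G$ have multiplicity $c$ in this multiset. There is a moderate sequence $\Pi$ of idempotent endomorphisms of $M_0$, of rank $c$, with the following property. Suppose that $\cA\subset W$ is an open annulus, and that on $\cA\times A_I$ the module $M$ is free, carries an integrable Robba connection extending the given one, and has an eigenbasis $(v_k)$. Then, in $(M_0|_{\cA})^\sharp$, we have $\Pi v_k=v_k$ if the weight of $v_k$ for $t$ lies in $\alpha$, and $\Pi v_k=0$ otherwise.
\end{proposition}

\begin{proof}
Let $\alpha=a+N$ be any class, and let $F\subset W$ be a finite set containing the Shilov boundary. Choose numbers $l_m$ such that $l_m/m\to\infty$, and such that $l_m/\langle a'-a\rangle_m\to0$ for each class $a'+N\neq\alpha$ that occurs in some $\Exp(M_y)$ with $y\in F$. This is possible because there are finitely many such classes, and $\langle a'-a\rangle_m/m\to\infty$ for each.

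Let $Q_m=g_m(\theta)$, where $g_m$ is the characteristic function of $\{z\mid\langle z-a\rangle_m\le l_m\}$. These operators have moderate norms by (\ref{eq:amice}). Let $v$ be a member of an eigenbasis of $M_y^\sharp$, where $y\in F$, and let $a'$ be its weight. For a moderate $f$, formula (\ref{eq:shift}) shows that $Q(fv)=f'v$, where $f'_m$ retains the terms in $t^n$ of $f_m$ with $\langle n+a'-a\rangle_m\le l_m$. If $a'\in\alpha$, the discarded terms have $|n|\geq l_m/2$. If $a'\notin\alpha$, the retained terms have $|n|\geq l_m$. By Lemma \ref{lem:functions} (i),
\begin{equation}\label{eq:Q}
Q(fv)=fv\ \text{ if }a'\in\alpha,\qquad Q(fv)=0\ \text{ if }a'\notin\alpha .
\end{equation}
Thus $Q$ induces an $\cO^\sharp$-linear projector on $M_y^\sharp$.

Take a closed interval $J\subset I$ with $|t_0|$ in its interior. Choose sections $e_i$ of $M$ and $\ell_i$ of $M^\vee$ on $W\times A_J$ with $\sum_i e_i\otimes\ell_i=\mathrm{id}$, and put
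\[
\Pi'_m=\sum_i(Q_me_i)\otimes\ell_i\,\Big|_{t=t_0}\in\operatorname{End}(M_0).
\]
This sequence is moderate. At each $y\in F$ it agrees with the projector (\ref{eq:Q}) up to a negligible error. Hence $\varepsilon=\Pi'^2-\Pi'$ is negligible on the Shilov boundary, and therefore on $W$. The series $h(x)=\big((1+4x)^{-1/2}-1\big)/2$ lies in $x\Z[[x]]$, so that
\[
\Pi_m=\Pi'_m+(2\Pi'_m-1)\,h(\varepsilon_m)
\]
is defined for most $m$. It satisfies $(2\Pi_m-1)^2=1$, so it is idempotent, and $\Pi-\Pi'$ is negligible.

The rank of $\Pi_m$ is constant on $W$ and equals its trace. At $y\in F$, the trace differs negligibly from the multiplicity of $\alpha$ in $\Exp(M_y)$. These two bounded integers are therefore equal for most $m$. As $F$ may contain any given point, we get (i). In view of (i), the proof of (\ref{eq:Q}) applies equally on $\cA\times A_I$, which gives (ii).
\end{proof}

\subsection{The residue formula.}

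\begin{para}\label{para:fuchs}
Let $\mathcal C$ be a smooth projective connected curve over $\Omega$ with good reduction. Choose $s\geq1$ distinct residue discs, with coordinates $x_1,\dots,x_s$. Let $W$ be the connected affinoid obtained by removing the discs $|x_j|<\delta$, where $\delta\in p^\Q$ and $\delta<1$. Let $M$ be a vector bundle with an integrable connection on $W\times A_I$. We assume that it is Robba for $t\,\partial/\partial t$, and that it is Robba for both variables on each box $\{|t|\in I,\ \delta<|x_j|<1\}$.

A vector bundle on a box is free on some smaller box. Indeed, on a closed box it is free outside the zeros of a nonzero function, and on a suitable smaller box one monomial of this function dominates the others. So, after shrinking $I$, we may choose open annuli $\cA_j\subset\{\delta<|x_j|<1\}$ such that $M$ is free on $\cA_j\times A_I$. Let $(v_{jk})_k$ be an eigenbasis there, and let $(a_{jk},b_{jk})$ be the weight of $v_{jk}$ for the variables $(t,x_j)$.
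\end{para}

\begin{proposition}\label{prop:fuchs}
For every $\alpha\in G$, we have
\[
\sum_{j=1}^s\ \sum_{k:\,a_{jk}\in\alpha}b_{jk}\in N .
\]
\end{proposition}

\begin{proof}
Take $c$ and $\Pi$ from Proposition \ref{prop:family}; we may assume that $c>0$. Let $b_j$ be the inner sum, put $\vartheta=x_j\,\partial/\partial x_j$, and let $u_j$ be the exterior product of the $v_{jk}$ with $a_{jk}\in\alpha$.

The operator $\vartheta$ preserves weights. By Proposition \ref{prop:basis} (ii), it preserves the span of these $v_{jk}$, and $\vartheta u_j=\beta_ju_j$ for a function $\beta_j$ of weight zero. By Lemmas \ref{lem:functions} (iii) and \ref{lem:eigenvalue}, we have $\beta_j\in\Omega^\sharp$ and
\begin{equation}\label{eq:beta}
|\beta_{j,m}-b_j|\le p^{-m}\quad\text{for most }m .
\end{equation}

We now restrict to $t=t_0$. The image of $\pi_m=\bigwedge^c\Pi_m$ is a line bundle on $W$, and $\nabla'_m=\pi_m\circ\nabla$ is a connection on it. Choose sections $e$ of $\bigwedge^cM_0$ and $\ell$ of its dual such that, with $w=\pi e$, the sequence $f=\ell(w)$ is not negligible on any $\cA_j$. To see that this is possible, note that for each $j$ the bilinear map $(e,\ell)\mapsto\ell(\pi e)\in\cO(\cA_j)^\sharp$ is nonzero, because $\pi$ has trace $1$. Over the infinite field $\Omega$, finitely many nonzero bilinear maps are simultaneously nonzero at some pair.

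Choose a circle $|x_j|=\rho_j$ in $\cA_j$, and let $W'\subset W$ be the complement of the discs $|x_j|<\rho_j$. For a meromorphic form $\omega$ on $W$, let $\Res_j\omega$ be the coefficient of $dx_j/x_j$ in its expansion on a thin annulus $\rho_j-\epsilon<|x_j|<\rho_j$. The residue theorem \cite[\S4]{Col} says that
\begin{equation}\label{eq:res}
\sum_{P\in W'}\Res_P\omega+\sum_j\Res_j\omega=0 .
\end{equation}
For a nonzero function $g$ on $\cA_j$, the integer $\Res_j\,dg/g$ is the left slope of $\log|g|$ at $\rho_j$. By Lemma \ref{lem:functions} (ii) and (\ref{eq:res}), the function $f_m$ has $O(m)$ zeros in $W'$. The same is then true of $w_m$.

We apply (\ref{eq:res}) to
\[
\omega_m=\nabla'_mw_m/w_m=\ell(\nabla'_mw_m)/f_m .
\]
Its residue at $P$ is the order of $w_m$ at $P$, so the first sum in (\ref{eq:res}) is an integer of size $O(m)$. On $\cA_j$ we have $w=g_ju_j$ modulo negligible sequences, where $g_j$ is moderate and not negligible. Hence $\nabla'_\vartheta w=(\vartheta g_j+\beta_jg_j)u_j$, and
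\[
g_j\,\ell(\nabla'_\vartheta w)-(\vartheta g_j+\beta_jg_j)f
\]
is negligible. By Lemma \ref{lem:functions} (ii), its norm at $\rho_j$ stays negligible after division by $g_jf$. Since $|\Res_j(h\,dx_j/x_j)|\le|h|_{\rho_j}$ for every meromorphic $h$, the difference
\[
\Res_j\omega_m-\Res_j\frac{dg_{j,m}}{g_{j,m}}-\beta_{j,m}
\]
is negligible. Its middle term is an integer of size $O(m)$.

Altogether, $\sum_j\beta_{j,m}+n_m$ is negligible for some integers $n_m=O(m)$. By (\ref{eq:beta}), we get $\sum_jb_j\equiv-n_m\pmod{p^m}$ for most $m$.
\end{proof}

\section{Exponents of overconvergent isocrystals.}

\subsection{Tame isocrystals.}

\begin{para}\label{para:chart}
Let $D$ be a normal crossing divisor on a smooth variety $Y$, and let $E$ be an overconvergent isocrystal on $Y\setminus D$. A \emph{chart} is a smooth formal lift $\fY$ of an affine open subset of $Y$, together with \'etale coordinates $t_1,\dots,t_d$ such that $D$ is defined by $t_1\cdots t_d=0$ and each $D_i=\{t_i=0\}$ is irreducible or empty. For $\epsilon\in p^\Q$ close to $1$, the isocrystal is realized by a vector bundle $M$ with an integrable connection on
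\[
S_\epsilon=\{y\in\fY_K\mid |t_1\cdots t_d(y)|\geq\epsilon\}.
\]

The coordinates identify the tube of $D_i$ with $W_i\times\{|t_i|<1\}$, where $W_i\subset\fY_K$ is the zero locus of $t_i$. Let $\xi_i$ be the Gauss point of $W_i$. Then $M_{\xi_i}$ is a solvable module on an annulus over $\mathcal H(\xi_i)$. We say that $E$ is \emph{tame} on $(Y,D)$ if each component of $D$ appears as a nonempty $D_i$ in some chart for which $M_{\xi_i}$ is Robba near the radius $1$.

The Shilov boundary of $S_\epsilon$ consists of the Gauss point of $\fY_K$ and of the Gauss points of radius $\epsilon$ over the $\xi_i$. This is seen from the formal model $u\,t_1\cdots t_d=\lambda$, where $|\lambda|=\epsilon$. For a point $y$ of $S_\epsilon$ with values in a complete extension of $K$, let $B(y)$ be the set of points with the same reduction as $y$ at which $|t_i/t_i(y)-1|<1$ for all $i$. It is an open unit polydisc in $S_\epsilon$.
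\end{para}

\begin{lemma}\label{lem:tame}
Assume that $E$ is tame on $(Y,D)$.

\textup{(i)} In every chart, for $\epsilon$ close to $1$, the module $M$ is Robba on $S_\epsilon$ for all $\theta_i$, and is trivial on every $B(y)$.

\textup{(ii)} If $g\colon(Y',D')\to(Y,D)$ is a morphism of normal crossing pairs with $g^{-1}(D)\subset D'$, then $g^*E$ is tame on $(Y',D')$.
\end{lemma}

\begin{proof}
(i) First take a chart in which $M_{\xi_1}$ is Robba, and shrink it so that $t_2,\dots,t_d$ are units. Put $L=\mathcal H(\xi_1)$ and $\partial=\partial/\partial t_i$ for some $i\geq2$. Let $R(\rho)\le1$ be the generic radius of convergence for $\partial$ at the Gauss point of radius $\rho$ over $\xi_1$. We claim that $R(\rho)$ is constant.

Take an eigenbasis $(v_k)$ of $M_{\xi_1}^\sharp$ on a relatively compact subannulus. After multiplying the $v_k$ by sequences $(t_1^{n_m})$ with $n_m=O(m)$, we may assume that weights in the same class are equal. The operator $\partial$ is bounded and commutes with $\theta_1$, so it preserves weights. By Proposition \ref{prop:basis} (ii) and Lemma \ref{lem:functions} (iii), its matrix has entries in $L^\sharp$.

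Fix a closed subannulus. For most $m$, the $v_{k,m}$ form a basis on it, and the constant matrix just found defines another action $\partial_m$ of the derivation $\partial$. The endomorphisms $\partial_m-\partial$ tend to zero. The radius $R_m$ of $\partial_m$ does not depend on $\rho$, since its matrix does not involve $t_1$. Now (\ref{eq:DR}), in a fixed basis, holds uniformly in $m$ and passes to the limit; this gives $R(\rho)\geq\lim R_m$. Conversely, the radius is $p^{-1/(p-1)}$ divided by the spectral norm, and the spectral norm $\inf_n\|\partial^n\|^{1/n}$ is upper semicontinuous in the operator. This gives $R(\rho)\le\lim R_m$, and the claim follows.

Overconvergence implies $R(\rho)\to1$ as $\rho\to1$, so $R(\rho)=1$. All the radii are thus maximal on the Shilov boundary of $S_\epsilon$, and $M$ is Robba for all $\theta_i$. Consequently the Taylor series
\begin{equation}\label{eq:taylor}
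\sum_{j_1,\dots,j_d}z_1^{j_1}\cdots z_d^{j_d}\binom{\theta_1}{j_1}\cdots\binom{\theta_d}{j_d}
\end{equation}
converges for $|z_i|<1$, and it trivializes $M$ on each $B(y)$.

Two lifts of an affine open subset are isomorphic. Two lifted equations of $D_1$ agree up to a unit modulo a uniformizer of $V$, so for $\epsilon$ close to $1$ the polydiscs $B(y)$ do not depend on the coordinates. Hence, in an arbitrary chart, all the radii are again maximal on the Shilov boundary of $S_\epsilon$, and the same argument applies.

(ii) Lift $g$ locally so that each $g^*t_i$ is a unit times a monomial. The lift maps $B(y')$ into $B(g(y'))$, so the pull-back is trivial on $B(y')$.
\end{proof}

\begin{remark}\label{rem:taylor}
Suppose that two maps $\psi,\psi'$ to $S_\epsilon$ satisfy $\psi'(y)\in B(\psi(y))$ for all $y$. Then (\ref{eq:taylor}), with $z_i=\psi'^*t_i/\psi^*t_i-1$, gives a horizontal isomorphism $\psi'^*M\cong\psi^*M$.
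\end{remark}

The following is Kedlaya's semistable reduction theorem without Frobenius structure. It makes no assertion on the exponents.

\begin{theorem}[{\cite[Theorem 3.1.3]{KedFam}}]\label{thm:ked}
Let $E$ be an overconvergent isocrystal on a smooth variety $U$. There are a smooth proper variety $Y_0$, a normal crossing divisor $D_0$ on it, and an alteration $Y_0\setminus D_0\to U$ such that the pull-back of $E$ is tame on $(Y_0,D_0)$.
\end{theorem}

\begin{corollary}\label{cor:alt}
For any compactification $\overline X$ of $U$, there is a generically \'etale alteration $f\colon Y\to\overline X$ such that $Y$ is smooth and projective, $D=f^{-1}(\overline X\setminus U)$ is a normal crossing divisor, and $f^*E$ is tame on $(Y,D)$.
\end{corollary}

\begin{proof}
Normalize $\overline X$ in the separable closure of $k(U)$ in $k(Y_0)$, and apply de Jong's theorem \cite[4.1]{dJ} to obtain $(Y,D)$. For a suitable iterated relative Frobenius morphism $Y'\to Y$, there is a rational map from $Y'$ to $Y_0$ over $U$. It is defined in codimension one. It sends points lying over $U$ into $Y_0\setminus D_0$, because the latter is proper over $U$. By Lemma \ref{lem:tame} (ii), the pull-back of $E$ to $Y'$ is tame.

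So each module $M_{\xi_i}$ on $Y$ becomes Robba after an extension of scalars and a substitution $t\mapsto t^{p^n}$. Near the radius $1$, a solvable module is the Frobenius antecedent of its pull-back, and the antecedent of a Robba module is Robba \cite[\S10.4]{KedBook}. Thus $f^*E$ is tame.
\end{proof}

\subsection{Exponents along curves and divisors.}

Until the end of \S\ref{ss:main} we assume that $k$ is algebraically closed. For a general $k$, the notions below refer to the base change to an algebraic closure.

A \emph{germ} $\gamma$ in $U$ consists of a smooth curve $\Gamma$, a closed point $o\in\Gamma$, and a morphism $\Gamma\setminus\{o\}\to U$; we shrink $\Gamma$ around $o$ freely. It is \emph{centered} at $x\in X\supset U$ if it extends to $\Gamma\to X$ and sends $o$ to $x$. Then $\ord_\gamma H$ denotes the order at $o$ of the pull-back of a $\Q$-Cartier divisor $H$ supported in $X\setminus U$. A \emph{cover} of $\gamma$ is its composite with a nonconstant map of pointed curves. We write $E_\gamma$ for the module defined by $\gamma^*E$ on the annulus $\epsilon<|s|<1$ at $o$, with $\epsilon$ close to $1$.

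\begin{lemma}\label{lem:curve}
Let $E$ be tame on $(Y,D)$, and let $\gamma$ be centered at a point lying on exactly one component $D_1$ of $D$. Then $E_\gamma$ is Robba, and in any chart around this point we have
\[
\Exp(E_\gamma)=\ord_\gamma(D_1)\cdot\Exp(M_{\xi_1}).
\]
In particular, $\Exp(M_{\xi_1})$ does not depend on the chart.
\end{lemma}

\begin{proof}
Shrink the chart so that $t_2,\dots,t_d$ are units. Lift $\gamma$ by $t_i=s^{n_i}u_i(s)$, where $u_i\in V[[s]]^\times$, $n_1=\ord_\gamma(D_1)$ and $n_i=0$ for $i\geq2$. By Remark \ref{rem:taylor}, we may replace each $u_i(s)$ by $u_i(0)$. Then $E_\gamma$ is the pull-back of a fiber $M_y$, with $y\in W_1$, by $t_1=u_1(0)s^{n_1}$. We conclude by Proposition \ref{prop:family} (i).
\end{proof}

\begin{definition}\label{def:exp}
Let $E$ be any overconvergent isocrystal on $U$. By Theorem \ref{thm:ked} for curves, a germ $\gamma$ has a cover $\gamma'$, of some ramification index $e$, such that $E_{\gamma'}$ is Robba. We put
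\[
\Exp_\gamma(E)=\tfrac1e\Exp(E_{\gamma'}),
\]
a multiset in $G_\Q$. It is independent of the cover by Lemma \ref{lem:curve} in dimension one.

We say that $E$ \emph{has exponents in $\Sigma$ along $\gamma$} if $E_{\gamma'}$ is $\Sigma$-unipotent for some cover $\gamma'$. By Remark \ref{rem:CM}, this holds if and only if $\Exp_\gamma(E)\subset\Sigma_\fu$ for every $\fu$.
\end{definition}

\begin{lemma}\label{lem:generic}
Let $X$ be a normal variety containing $U$ as a smooth dense open subset, and let $T\subset X\setminus U$ be a prime divisor. There are a dense open subset $T^\circ\subset T$, independent of $\fu$, and a multiset $\Exp_T(E)$ in $G_\Q$ such that
\[
\Exp_\gamma(E)=\ord_\gamma(T)\cdot\Exp_T(E)
\]
for every germ $\gamma$ centered on $T^\circ$.
\end{lemma}

\begin{proof}
Apply Corollary \ref{cor:alt} to a compactification of $X$. Let $T^\circ$ consist of the points $x\in T$ near which $X$ is smooth, $X\setminus U$ coincides with $T$, the map $f$ is finite, and $D$ has no singular point in the fibers of $f$. It is dense and open in $T$.

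Fix a component $D_1$ of $D$ dominating $T$, and let $e_1$ be its multiplicity in $f^*T$. Let $\gamma$ be centered at $x\in T^\circ$. Since $f$ is finite and flat near $x$, a cover of $\gamma$ lifts to a germ centered at any prescribed point of $f^{-1}(x)$, in particular at a point of $D_1$. By Lemma \ref{lem:curve}, we may take $\Exp_T(E)=\frac1{e_1}\Exp(M_{\xi_1})$.
\end{proof}

We say that $E$ \emph{has exponents in $\Sigma$ along $T$} if it has exponents in $\Sigma$ along one germ centered on $T^\circ$, or equivalently along all of them. To check this without knowing $T^\circ$, it suffices to find such a germ through each point of a dense subset of $T$.

\subsection{An inequality on surfaces.}

\begin{proposition}\label{prop:nef}
Let $Y$ be a smooth projective surface, let $E$ be tame on $(Y,D)$, and let $\phi\colon G_\Q\to\Q$ be a linear form. For each component $C$ of $D$ put $\mu_C=\max\phi(\Exp_C(E))$, and let $\Delta=\sum_C\mu_CC$.

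Then $\Delta\cdot C\geq0$ for every component $C$ of $D$.
\end{proposition}

\begin{proof}
\emph{First, we choose coordinates along $C$.}
By Bertini's theorem, there is a rational function $t$ with divisor $C+H_1-H_2$, where $H_1$ and $H_2$ are smooth curves and $D+H_1+H_2$ has normal crossings. Choose a chart $\fY_0$ meeting $C$, with coordinates $(t,x_0)$ such that $t=0$ defines $C$ and $x_0$ is a unit. Let $P_1,\dots,P_s$ be the points of $C$ outside this chart.

Near $P_j$, choose a smooth curve $D_j$ transversal to $C$ such that $D\cup H_1\cup H_2\subset C\cup D_j$. If $D_j\not\subset D$, then $E$ is tame along $D_j$ with zero exponents, and we put $\mu_{D_j}=0$. Choose a chart $\fY_j$ for $C\cup D_j$ around $P_j$, in which $C\cap D_j=\{P_j\}$ and which contains no other $P_i$. We take its coordinates $(t_j,x_j)$ so that $C=\{t_j=0\}$, $D_j=\{x_j=0\}$ and $t=t_jx_j^{n_j}$ on the special fiber. Since $\operatorname{div}(t)\cdot C=0$, we have $\sum_jn_j=-C^2$. Therefore
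\begin{equation}\label{eq:int}
\Delta\cdot C=\sum_j(\mu_{D_j}-n_j\mu_C).
\end{equation}

\emph{Next, we construct a module as in \ref{para:fuchs}.}
On the part of the overlap of the two charts where $x_j$ is a unit, $t$ is a smooth morphism to the affine line. We may therefore identify $\fY_j$ with $\fY_0$ there in such a way that $t_jx_j^{n_j}$ corresponds to $t$. The formal curves $\{t_j=0\}$ then glue to $\{t=0\}\subset\fY_0$ and form a smooth projective lift $\fC$ of $C$. No cocycle condition arises, because along $C$ any two of the charts $\fY_j$ with $j\geq1$ meet inside $\fY_0$.

Over the overlap, the two charts give two product decompositions of the tube of $C$, both with second coordinate $t$. They agree modulo $t$. By Remark \ref{rem:taylor}, the two resulting modules on the product are isomorphic.

Choose $\epsilon$ as in Lemma \ref{lem:tame} for all the charts, and an open interval $I$ with closure in $(\epsilon,1)$. Take $\delta<1$ so close to $1$ that the conditions $|t|\in I$ and $\delta\le|x_j|\le1$ imply $|t_j|<1$ and $|t_jx_j|>\epsilon$. Let $W$ be the complement in $\fC_\Omega$ of the discs $|x_j|<\delta$. The modules given by the charts glue to a module $M$ on $W\times A_I$. It satisfies the assumptions of \ref{para:fuchs} by Lemma \ref{lem:tame} (i).

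\emph{Finally, we identify the weights.}
Let $(a_{jk},b_{jk})$ be as in \ref{para:fuchs}, and restrict the eigenbasis to a smaller box for the coordinates $(t_j,x_j)$. Its weights become $(a_{jk},\,b_{jk}+n_ja_{jk})$.

A slice $t_j=\lambda$ of this box is a fiber of the product decomposition of the tube of $D_j$. The part $|t_j|\geq|\lambda|$ of the base $\{x_j=0\}$ is a connected affinoid. It contains the Gauss point of the base, and its product with the annulus in $x_j$ lies in $S_\epsilon$. Proposition \ref{prop:family} (i) thus shows that the $b_{jk}+n_ja_{jk}$ represent $\Exp_{D_j}(E)$. In the same way, the $a_{jk}$ represent $\Exp_C(E)$.

Choose a class $\alpha\in G$ among the $a_{jk}$ with $\phi(\alpha)=\mu_C$, and let $c>0$ be its multiplicity. If $a_{jk}\in\alpha$, then $\phi(b_{jk})\le\mu_{D_j}-n_j\mu_C$. By Proposition \ref{prop:fuchs} and (\ref{eq:int}),
\[
0=\sum_j\sum_{k:\,a_{jk}\in\alpha}\phi(b_{jk})\le c\,\Delta\cdot C.\qedhere
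\]
\end{proof}

\section{Purity and overholonomicity.}

\subsection{Main Theorem.}\label{ss:main}

Let $X$ be a normal variety, let $U\subset X$ be a smooth dense open subset, and let $E$ be an overconvergent isocrystal on $U$. The letter $T$ runs through the prime divisors of $X$ contained in $X\setminus U$.

\begin{theorem}\label{thm:max}
Let $\phi\colon G_\Q\to\Q$ be a linear form, and let $H$ be a $\Q$-Cartier $\Q$-divisor on $X$ supported in $X\setminus U$. Assume that $\max\phi(\Exp_T(E))\le\mult_TH$ for every $T$. Then
\[
\max\phi(\Exp_\gamma(E))\le\ord_\gamma H
\]
for every germ $\gamma$ centered on $X$.

In particular, if $X$ is smooth, then $\Exp_\gamma(E)$ is contained in the Minkowski sum of convex hulls $\sum_T\ord_\gamma(T)\Conv(\Exp_T(E))$.
\end{theorem}

\begin{proof}
Let $Z$ be the complement in $X\setminus U$ of the sets $T^\circ$. It is closed and has codimension at least two. The inequality holds for germs centered outside $Z$: on $U$ both sides vanish, and on $T^\circ$ we use Lemma \ref{lem:generic}. So let $\gamma$ be centered on $Z$. We may assume that $X$ is affine.

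\emph{First, we pass to a surface.}
The closure of the image of $\gamma$ is a curve not contained in $Z$. By prime avoidance, we can choose successively $\dim X-2$ functions vanishing on this curve, whose common zero locus has pure dimension two and meets $Z$ in a finite set. Let $X_1$ be the normalization of a component that contains the curve. Let $U_1$ be the smooth locus of the preimage of $U$ in $X_1$.

Apply Corollary \ref{cor:alt} to $U_1$ and a projective compactification $\overline X_1$ of $X_1$. We obtain $f\colon Y\to\overline X_1$ and $D$. A cover of $\gamma$ lifts to a germ $\gamma'$ in $Y\setminus D$ centered on $D$. After blowing up crossing points of $D$, we may assume that its center lies on only one component. Indeed, these blow-ups perform the Euclidean algorithm on the orders of $\gamma'$ along the two components. Tameness is preserved by Lemma \ref{lem:tame} (ii).

\emph{Next, we use negativity.}
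Let $\Delta$ be as in Proposition \ref{prop:nef}. Let $h\colon f^{-1}(X_1)\to X$ be the natural map. On $f^{-1}(X_1)$, write
\[
\Delta-h^*H=\Delta_+-\Delta_-
\]
with effective divisors $\Delta_\pm$ having no common component. Both are supported in $D$.

If a component $C$ is not contracted by $f$, then $h$ maps its general point outside $Z$. The inequality already known for a germ transversal to $C$ at such a point shows that $C$ does not occur in $\Delta_+$. Thus every component $C$ of $\Delta_+$ is a complete curve contracted by $f$. For such a curve, $h^*H\cdot C=0$, and $\Delta\cdot C\geq0$ by Proposition \ref{prop:nef}. Hence
\[
\Delta_+^2=\Delta\cdot\Delta_++\Delta_-\cdot\Delta_+\geq0 .
\]
On the other hand, $\Delta_+$ is orthogonal to the pull-back of an ample divisor on $\overline X_1$, which has positive square. By the Hodge index theorem, the effective divisor $\Delta_+$ is zero. So $\Delta\le h^*H$, and Lemma \ref{lem:curve} gives the inequality for $\gamma'$, hence for $\gamma$.

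For the last assertion, take $H=\sum_T\max\phi(\Exp_T(E))\,T$ for each $\phi$. A point of a $\Q$-vector space outside a polytope is separated from it by a linear form.
\end{proof}

\begin{theorem}\label{thm:purity}
If $E$ has exponents in $\Sigma$ along every $T$, then it has exponents in $\Sigma$ along every germ centered on $X$.
\end{theorem}

\begin{proof}
Fix $\fu$, and let $\phi$ be a linear form on $G_\Q$ vanishing on $\Sigma_\fu$. Apply Theorem \ref{thm:max} to $\phi$ and to $-\phi$, with $H=0$. We find that $\phi$ vanishes on $\Exp_\gamma(E)$. Hence $\Exp_\gamma(E)\subset\Sigma_\fu$. As this holds for every $\fu$, we conclude by the criterion in Definition \ref{def:exp}.
\end{proof}

\subsection{Overholonomicity.}

The field $k$ is again an arbitrary perfect field.

\begin{para}\label{para:caro}
We use two known results. First, if $E$ is tame on $(Y,D)$ and the modules $M_{\xi_i}$ are $\Sigma$-unipotent, then $E$ has $\Sigma$-unipotent monodromy in the sense of Shiho, and extends to a logarithmic isocrystal on $(Y,D)$ (\cite{ShiLog}, \cite[\S1.5]{ShiCut}).

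Second, Caro \cite{Car} attaches to $\Sigma/\Z$ a class of \emph{quasi-$\Sigma$-unipotent} complexes of arithmetic $\sD$-modules. They are overholonomic, and they are stable under the six operations and under base change. They include every overconvergent isocrystal that acquires $\Sigma$-unipotent monodromy on a generically \'etale alteration.
\end{para}

\begin{theorem}\label{thm:overhol}
Let $U$ be a smooth dense open subset of a normal proper variety $X$. Let $E$ be an overconvergent isocrystal on $U$ that has exponents in $\Sigma$ along every prime divisor of $X$ contained in $X\setminus U$.

\textup{(i)} The isocrystal $E$ acquires $\Sigma$-unipotent monodromy on a generically \'etale alteration.

\textup{(ii)} Suppose that $X$ is the special fiber of a smooth proper formal scheme $\sP$, and that $X\setminus U$ is a divisor. Then the $\sD^\dag_{\sP,\Q}$-module $\mathrm{sp}_*E$ is quasi-$\Sigma$-unipotent. In particular, it is overholonomic.

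\textup{(iii)} For every morphism $g\colon U'\to U$ from a smooth variety, $H^*_{\mathrm{rig}}(U',g^*E)$ is finite-dimensional.
\end{theorem}

\begin{proof}
Since $X$ is proper, Theorem \ref{thm:purity} shows that $E$ has exponents in $\Sigma$ along every germ. Take $(Y,D)$ from Corollary \ref{cor:alt}. Lemma \ref{lem:curve} shows that each $\Exp(M_{\xi_i})$ maps into $\Sigma_\fu$ for every $\fu$. So $M_{\xi_i}$ is $\Sigma$-unipotent by Remark \ref{rem:CM}. Now (i) and (ii) follow from \ref{para:caro}.

For (iii), the spectral sequence of an open covering allows us to assume that $U'$ is affine and \'etale over $\mathbb A^d_k$. There is then a finite \'etale map $h\colon U'\to\mathbb A^d_k$ \cite[Proposition 5.2]{Ach}. Put $E'=h_*g^*E$, which has the same cohomology as $g^*E$. On a suitable cover of any germ in $\mathbb A^d_k$, the map $h$ splits, and $E'$ becomes a direct sum of pull-backs of $E$. Hence $E'$ has exponents in $\Sigma$ along every germ. By (ii), $\mathrm{sp}_*E'$ is a coherent $\sD^\dag_\Q$-module on $\widehat{\mathbb P^d_V}$. Its direct image to $\operatorname{Spf}V$ is coherent and computes $H^*_{\mathrm{rig}}(\mathbb A^d_k,E')$ up to a shift \cite[\S4.3]{Ber}.
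\end{proof}

\begin{corollary}\label{cor:small}
Let $U$ be a smooth open subset of a normal proper variety, with complement of codimension at least two. Then every overconvergent isocrystal on $U$ is quasi-unipotent along every germ, and has finite-dimensional rigid cohomology.
\end{corollary}

\begin{proof}
Apply Theorems \ref{thm:purity} and \ref{thm:overhol} with $\Sigma=\Z_p\cap\Q$.
\end{proof}

\begin{corollary}\label{cor:alg}
Let $\mathcal X$ be a smooth projective $V$-scheme with completion $\sP$, and let $\mathcal T$ be a relative effective divisor whose special fiber is reduced. Let $M$ be a vector bundle with an integrable connection on $(\mathcal X\setminus\mathcal T)_K$. Assume that $M$ has regular singularities along the components of $\mathcal T_K$, with exponents in $\Sigma$, and that its restriction to a strict neighborhood defines an overconvergent isocrystal $E$ on $(\mathcal X\setminus\mathcal T)_k$.

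Then $E$ has exponents in $\Sigma$ along every germ, and $\mathrm{sp}_*E$ is a quasi-$\Sigma$-unipotent, hence overholonomic, $\sD^\dag_{\sP,\Q}$-module.
\end{corollary}

\begin{proof}
We check the hypothesis of Theorem \ref{thm:overhol}, for which we may assume that $k$ is algebraically closed. Outside a closed subset of $\mathcal X_K$ of codimension at least two, $M$ extends to a vector bundle with a logarithmic connection. The special fiber of the closure of this subset has codimension at least two in $\mathcal X_k$. Take a smooth point of $\mathcal T_k$ outside it, and a smooth curve over $V$ transversal to $\mathcal T$ at that point.

On the residue disc of this curve, $M$ has a single singular point, which we take as the origin. It is regular, with exponents in $\Sigma$. Their differences are non-Liouville, so the formal reduction to a constant matrix converges near the origin \cite[\S13.2]{KedBook}. Hence $M$ is $\Sigma$-unipotent on a small punctured disc. Let $R(\rho)$ be the generic radius of convergence. The function $-\log(R(\rho)/\rho)$ is non-negative and convex in $\log\rho$. It vanishes for small $\rho$ and tends to zero as $\rho\to1$, so it vanishes identically. Thus $M$ is Robba on the whole punctured disc. Since $\Exp(M)$ does not depend on the subannulus, $E$ has exponents in $\Sigma$ along this germ. The centers of such germs are dense in $\mathcal T_k$.
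\end{proof}

\begin{remark}
Corollary \ref{cor:alg} does not require a resolution of $(\mathcal X,\mathcal T)$ that is smooth over $V$. For example, it applies to a hyperplane arrangement whose hyperplanes stay distinct modulo $p$, even if their intersection lattice changes. Restricting $M$ to curves gives ordinary differential equations whose singular points may collide modulo $p$, and whose $p$-adic exponents nevertheless lie in $\Sigma$. We do not prove that an arbitrary equation over $\overline{\Q}$ with colliding singular points is free of Liouville exponents; our argument uses the integrability in a second variable.
\end{remark}

\begin{thebibliography}{Ked22b}

\bibitem[Ach17]{Ach} P. Achinger, \emph{Wild ramification and $K(\pi,1)$ spaces}, Invent. Math. \textbf{210} (2017).

\bibitem[Ami64]{Ami} Y. Amice, \emph{Interpolation $p$-adique}, Bull. Soc. Math. France \textbf{92} (1964).

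\bibitem[Ber02]{Ber} P. Berthelot, \emph{Introduction \`a la th\'eorie arithm\'etique des $\mathscr D$-modules}, Ast\'erisque \textbf{279} (2002).

\bibitem[Car11]{CarHol} D. Caro, \emph{Overcoherence implies holonomicity}, arXiv:1103.1579.

\bibitem[Car18]{Car} D. Caro, \emph{Unipotent monodromy and arithmetic $\mathscr D$-modules}, Manuscripta Math. \textbf{156} (2018).

\bibitem[CT12]{CT} D. Caro and N. Tsuzuki, \emph{Overholonomicity of overconvergent $F$-isocrystals over smooth varieties}, Ann. of Math. \textbf{176} (2012).

\bibitem[CM97]{CM} G. Christol and Z. Mebkhout, \emph{Sur le th\'eor\`eme de l'indice des \'equations diff\'erentielles $p$-adiques II}, Ann. of Math. \textbf{146} (1997).

\bibitem[Col89]{Col} R. Coleman, \emph{Reciprocity laws on curves}, Compositio Math. \textbf{72} (1989).

\bibitem[dJ96]{dJ} A. J. de Jong, \emph{Smoothness, semi-stability and alterations}, Publ. Math. IH\'ES \textbf{83} (1996).

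\bibitem[Dwo97]{Dwo} B. Dwork, \emph{On exponents of $p$-adic differential modules}, J. Reine Angew. Math. \textbf{484} (1997).

\bibitem[DR80]{DR} B. Dwork and P. Robba, \emph{Effective $p$-adic bounds for solutions of homogeneous linear differential equations}, Trans. Amer. Math. Soc. \textbf{259} (1980).

\bibitem[Gac99]{Gac} F. Gachet, \emph{Structure fuchsienne pour des modules diff\'erentiels sur une polycouronne ultram\'etrique}, Rend. Sem. Mat. Univ. Padova \textbf{102} (1999).

\bibitem[Kas81]{Kas} M. Kashiwara, \emph{Quasi-unipotent constructible sheaves}, J. Fac. Sci. Univ. Tokyo Sect. IA Math. \textbf{28} (1981).

\bibitem[Ked06]{KedFin} K. S. Kedlaya, \emph{Finiteness of rigid cohomology with coefficients}, Duke Math. J. \textbf{134} (2006).

\bibitem[Ked22a]{KedBook} K. S. Kedlaya, \emph{$p$-adic differential equations}, second edition, Cambridge University Press, 2022.

\bibitem[Ked22b]{KedFam} K. S. Kedlaya, \emph{Monodromy representations of $p$-adic differential equations in families}, arXiv:2209.00593.

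\bibitem[Miy19]{Miy} K. Miyatani, \emph{Generalized hypergeometric arithmetic $\mathscr D$-modules under a $p$-adic non-Liouvilleness condition}, arXiv preprint, 2019.

\bibitem[Rob73]{Rob} A. Robinson, \emph{Function theory on some nonarchimedean fields}, Amer. Math. Monthly \textbf{80} (1973).

\bibitem[Shi10]{ShiLog} A. Shiho, \emph{On logarithmic extension of overconvergent isocrystals}, Math. Ann. \textbf{348} (2010).

\bibitem[Shi11]{ShiCut} A. Shiho, \emph{Cut-by-curves criterion for the log extendability of overconvergent isocrystals}, Math. Z. \textbf{269} (2011).

\bibitem[Wan25]{Wan} P. Wang, \emph{On generalized Fuchs theorem over relative $p$-adic polyannuli}, arXiv:2502.05528.

\end{thebibliography}

\end{document}
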